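\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\newcommand{\nd}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tr}{\operatorname{Trace}}

\begin{document}

\title[Conformally invariant Yang-Mills type energies]
{Classification and uniqueness of conformally invariant Yang-Mills type
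energies in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all conformally invariant natural actions for a metric and a
gauge connection, in every even dimension $n\geq6$, in any signature, and
for any structure group. Each is a sum of a higher Yang-Mills energy,
multiples of the total $Q$-curvature and of the Euler integral, and the
integral of an ambient curvature invariant that is at least cubic.

We also prove a rigidity theorem: a conformally invariant natural tensor of
order at most $n$ is determined by its linear part and by its values on
Yang-Mills connections over Ricci-flat metrics. It follows that the higher
Yang-Mills equation is the only conformally invariant equation of its order
that these connections satisfy. The theorem of Gover, Peterson, and Sleigh
on the tractor connection and the obstruction tensor is a special case, in
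all even dimensions. A further consequence is the conjecture of Boulanger
and Rovere that the total $Q$-curvature is the only conformal gravity action
with an Einstein sector.
\end{abstract}

\maketitle

\section{Introduction}

The Yang-Mills action $\int_M\langle F,F\rangle\,d\mu$ of a gauge connection
$A$ depends only on the conformal class of the metric when $M$ has
dimension~4, and in no other dimension. For closed 6-manifolds, Gover,
Peterson, and Sleigh \cite{GPS} found the substitute
\begin{equation}\label{GPSaction}
\int_M\langle F,Q_2^AF\rangle\,d\mu,\qquad Q_2^A=d_A\delta_A-4P\#+2J,
\end{equation}
where $Q_2^A$ is an operator of Branson and Gover \cite{BG}. Their main
theorem evaluates the Euler-Lagrange operator of \eqref{GPSaction} on the
conformal tractor connection $\nd^{\cT}$. The result is the Fefferman-Graham
obstruction tensor $\cO_{ab}$, just as the Yang-Mills operator yields the
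Bach tensor in dimension~4 \cite{GSS}. They point out that
\eqref{GPSaction} is not the only invariant action, and they take their
theorem as evidence that it is the preferred one.

These results have since been extended to all even dimensions $n$. Gover,
Latini, Waldron, and Zhang \cite{GLWZ} constructed a higher Yang-Mills
energy and its gradient, which we denote by $\fD_n$, from the Yang-Mills
problem on a Poincar\'e-Einstein manifold. Blitz, Gover, Kopi\'nski, and
Waldron \cite{BGKW} proved that $\fD_n\nd^{\cT}$ is the obstruction tensor,
and that $\fD_nA=0$ whenever $A$ is Yang-Mills for an Einstein metric. See
also \cite{GM} for dimension~8, and \cite{Jiang} for solutions and their
stability. All of this work concerns one particular action. Two questions
remain. What are \emph{all} the conformally invariant actions? And what, if
anything, singles this one out?

Both questions have a history for actions of the metric alone. There the
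first was answered by Alexakis \cite{Al}: the integrand is the sum of a
pointwise conformal invariant, a multiple of the Pfaffian $\Pf$, and a
divergence. A cohomological treatment is given in \cite{BFL}. As for the
second, Einstein metrics solve the Euler-Lagrange equations of the integral
of Branson's $Q$-curvature \cite{Br,GH}. L\"u, Pang, and Pope \cite{LPP}
showed that in dimension~6 there is essentially only one invariant action
with this property. Boulanger and Rovere \cite{BR} did the same in
dimension~8, and conjectured that this holds in every even dimension.

We answer both questions, with a connection present, for all even $n\geq6$.
Theorem~\ref{Classification} states that the integral of a natural scalar
$L(g,A)$ is conformally invariant if and only if
\begin{equation}\label{Decomp}
L=L_\beta+c_1Q+c_2\Pf+\tilde I+\nd_aU^a .
\end{equation}
Here $L_\beta$ is the higher Yang-Mills Lagrangian for an invariant
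symmetric form $\beta$ on the gauge algebra. The term $\tilde I$ is a
combination of complete contractions, with at least three factors, of
derivatives of the curvatures of the ambient metric and an ambient
connection.

The second question is settled by a rigidity theorem. Call $(g,A)$ a
\emph{vacuum pair} if $\mathrm{Ric}=0$ and $\delta_AF=0$.
Theorem~\ref{Rigidity} says that a conformally invariant natural tensor of
order at most $n$ is zero as soon as it has no linear part and vanishes on
vacuum pairs. The bound $n$ is sharp. We deduce that $\fD_n$ and $\cO_{ab}$
are characterised, among all conformal invariants of their type, by
vanishing on vacuum pairs (Theorem~\ref{UniqueTensors}). The corresponding
statement for actions is Theorem~\ref{UniqueActions}, which includes the
conjecture of \cite{BR}.

The same theorem explains the main result of \cite{GPS}. We show in
Theorem~\ref{Tractor} that \emph{any} conformally invariant operator of the
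type of $\fD_n$ sends the tractor connection to an explicit multiple of the
obstruction tensor, provided only that it annihilates the tractor
connections of Ricci-flat metrics. Applied to $\fD_n$, this gives the
identities of \cite{GPS} and \cite{BGKW}. In dimension~6 we also prove the
converse of the theorem of \cite{GPS}: up to scale and terms not involving
the connection, no other invariant action has the obstruction-flat condition
as its equation for $\nd^{\cT}$. This converse fails for every even
$n\geq8$.

Several of our tools are borrowed. Reduction to leading terms on flat space
is standard in conformal invariant theory \cite{BEGr}.
Proposition~\ref{Descent} is a form of the descent method of local BRST
cohomology \cite{BBH,BFL}, and for metrics its second part goes back to
Gilkey \cite{Gi}. Continuation in the dimension is Branson's device
\cite{Br}. Section~\ref{AmbientSect} is mostly an ambient version of the
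construction of \cite{GLWZ}, included to fix normalisations and to cover all
signatures and groups. The main new steps are
Propositions~\ref{SymbolRigidity} and~\ref{PrimaryRep}. We do not use the
theorem of Alexakis, which is recovered by taking the trivial group.

\section{Notation and background}

Throughout, $n\geq6$ is even and $m=n/2-2$. Metrics have a fixed but
arbitrary signature, and $\eta$ is the flat metric of this signature on
$\R^n$. We use the conventions of \cite{GPS}. Thus $R$, $C$, $P$, and $B$
are the Riemann, Weyl, Schouten, and Bach tensors, $J=P_a{}^a$,
$\Delta=\nd^a\nd_a$, and $(\delta_AF)_b=-\nd^aF_{ab}$. The symbol $P\#$
denotes the action of $P$ on tensors as a derivation. Let $G$ be any Lie
group, with Lie algebra $\fg$. A \emph{pair} $(g,A)$ consists of a metric
and a connection on a principal $G$-bundle, and $F$ is the curvature of $A$.
Vacuum pairs are allowed to be local; no compactness is assumed of them.

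\subsection{Natural tensors}
Let $\mathbb V$ be a finite-dimensional $G$-module. A \emph{natural tensor
of order $w>0$} with values in $\mathbb V$ is a linear combination of metric
contractions of products
\[
g\otimes\dots\otimes g\otimes\nd^{j_1}R\otimes\dots\otimes\nd^{j_p}R
\otimes\nd^{j_{p+1}}F\otimes\dots\otimes\nd^{j_{p+q}}F,
\qquad \textstyle\sum_i(j_i+2)=w,
\]
to each of which a $G$-map $\fg^{\otimes q}\to\mathbb V$ has been applied.
As in \cite{Al}, the orientation is not used. We say that the tensor has
\emph{degree at least $k$} if it can be written with $p+q\geq k$ in every
term. Such a tensor is zero if $2k>w$. A natural tensor is
\emph{conformally invariant} if replacing $g$ by $e^{2\Upsilon}g$ multiplies
it by a fixed power of $e^\Upsilon$.

An \emph{action} is a functional $\int_ML\,d\mu$, where $L$ is a real
natural scalar of order $n$. It is \emph{conformally invariant} if on every
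closed $M$ it depends only on $A$ and the conformal class of $g$. Germs of
pairs, and small compactly supported perturbations of the flat pair, can be
transplanted to a torus. In particular the gradients of an invariant action
are conformally invariant natural tensors. The gradient in $A$ is a
$\fg^*$-valued 1-form of order $n-1$.

We use the following facts from \cite{Br,FG,GH}. Being identities between
natural tensors, they hold in every signature. The $Q$-curvature is a
natural scalar of order $n$ with conformally invariant integral. The
gradient of this integral is a non-zero multiple of $\cO_{ab}$. The tensor
$\cO_{ab}$ is natural of order $n$, is conformally invariant, and vanishes
for Einstein metrics. We normalise it so that, up to terms of degree at
least~2,
\[
\cO_{ab}=\Delta^m(\Delta P_{ab}-\nd_a\nd_bJ)=\Delta^mB_{ab}.
\]
For $n=6$ this is $16$ times the tensor used in \cite{GPS}. The Pfaffian
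$\Pf$ is a contraction of $n/2$ copies of $R$, and its integral has zero
gradient.

\subsection{Symbols}
Let $T$ have degree at least $k$. On the trivial bundle over $\R^n$,
\[
T(\eta+\epsilon h,\epsilon a)=\epsilon^kT_k(h,a)+O(\epsilon^{k+1}).
\]
To obtain $T_k$ one keeps the terms with $k$ factors, linearises each
curvature, and replaces $\nd$ by $\p$. We call $T_1$ the \emph{linear part}
of $T$. We often use the following standard fact:
\begin{equation}\label{Raise}
\text{if $T_k=0$, then $T$ has degree at least $k+1$.}
\end{equation}
Indeed, in normal coordinates and radial gauge, $T$ is an equivariant
polynomial in the Taylor coefficients of $g-\eta$ and $A$, and these
coefficients are themselves natural tensors \cite{ABP}. If $T_k=0$, the
polynomial has no terms of degree at most $k$, and \eqref{Raise} follows
from Weyl's theorem on orthogonal invariants.

Take the part of $T_k$ of degree $p$ in $h$ and $q=k-p$ in $a$, polarise it,
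and expand it in a basis of the $G$-maps $\fg^{\otimes q}\to\mathbb V$. This
gives $k$-linear operators $f(\phi_1,\dots,\phi_k)$ with constant
coefficients. In a \emph{metric slot}, $\phi_i$ is a symmetric 2-tensor and
we put $\ell_i=2$. In a \emph{gauge slot}, $\phi_i$ is a real 1-form and we
put $\ell_i=1$. We identify $f$ with the polynomial obtained by evaluating
it at $x=0$ on the fields
\begin{equation}\label{Waves}
\phi_i=u_i^{\otimes\ell_i}e^{\xi_i\cdot x}.
\end{equation}
These polynomials are the \emph{symbols} of $T_k$. They are homogeneous of
degree $\ell_i$ in $u_i$. A monomial of degree $e_i$ in $\xi_i$ has
\emph{order} $e_i+2-\ell_i$ in slot $i$. In a symbol each slot has order at
least~2, and the orders add up to the order of $T$.

Put $\zeta=\xi_1+\dots+\xi_k$. Multiplication by $\zeta$ corresponds to
differentiation of $f(\phi_1,\dots,\phi_k)$. We write $\int f$ for the
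multilinear form $\int_{\R^n}f(\phi_1,\dots,\phi_k)\,dx$ on compactly
supported fields. Integration by parts shows that $\int f=0$ if and only if
$f$ vanishes on $\zeta=0$.

\subsection{Special conformal transformations}
For $b\in\R^n$, let $V_b=(b\cdot x)x-\frac12|x|^2b$. These vector fields
commute, and $\Lie_{V_b}\eta=2(b\cdot x)\eta$. They act on fields by
\[
V_b\cdot h=\Lie_{V_b}h-2(b\cdot x)h,\qquad V_b\cdot a=\Lie_{V_b}a .
\]
On a field of the form \eqref{Waves}, this action is the operator
\[
(b\cdot x)(x\cdot\xi+2-\ell)-\tfrac12|x|^2\,b\cdot\xi
+(u\cdot x)\,b\cdot\p_u-(b\cdot u)\,x\cdot\p_u .
\]
So $\sum_if(\dots,V_b\cdot\phi_i,\dots)$, evaluated at $x=0$, is
$b\cdot Kf$. Here $K=\sum_iK_i$, and
\begin{equation}\label{KDef}
K_i=(\xi_i\cdot\p_{\xi_i}+2-\ell_i)\p_{\xi_i}
-\tfrac12\xi_i\Delta_{\xi_i}
+(u_i\cdot\p_{\xi_i})\p_{u_i}-u_i(\p_{\xi_i}\cdot\p_{u_i}).
\end{equation}
The components of the vector-valued operator $K$ commute.

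Near any point $x$, the field $V_b$ is the sum of a translation, a rotation,
a dilation with factor $b\cdot x$, and the field $V_b$ centred at $x$. Hence
for an $O(\eta)$-invariant scalar $f$ of order $n$,
\begin{equation}\label{Ward}
\textstyle\sum_if(\dots,V_b\cdot\phi_i,\dots)
=\operatorname{div}\big(f(\phi)V_b\big)+(b\cdot Kf)(\phi).
\end{equation}

\begin{defn}
A polynomial $f$ is \emph{primary} if $Kf=0$ and $\Delta_{u_i}f=0$ for all
$i$.
\end{defn}

\begin{prop}\label{InvPrimary}
If $T$ is conformally invariant and has degree at least $k$, then every
component of every symbol of $T_k$ is primary.
\end{prop}
\begin{proof}
Rescaling $\eta+\epsilon h$ by $e^{2\epsilon\Upsilon}$ shows that
$T_k(h+2\Upsilon\eta,a)=T_k(h,a)$. This gives $\Delta_{u_i}f=0$. The
infinitesimal diffeomorphism $V_b$, combined with the rescaling by
$-b\cdot x$, changes $(\eta+\epsilon h,\epsilon a)$ by
$\epsilon(V_b\cdot h,V_b\cdot a)$. It does not change $T$ at the origin,
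where $V_b$, $\p V_b$, and $b\cdot x$ vanish. This gives $Kf=0$.
\end{proof}

\begin{prop}\label{LinearParts}
The linear part of a conformally invariant natural $\mathbb V$-valued 1-form
of order $n-1$ is that of $\tau\big((-\Delta)^m\delta_AF\big)$, for a unique
$G$-map $\tau:\fg\to\mathbb V$. The linear part of a conformally invariant
natural 2-tensor of the metric alone, of order $n$, is a multiple of that of
$\cO_{ab}$.
\end{prop}
\begin{proof}
By the Bianchi identities, the only linear terms available in the first case
are $\Delta^m\p^aF_{ab}$ and $\Delta^m\p_bJ$. In the second case they are
$\Delta^{m+1}P_{ab}$, $\Delta^m\p_a\p_bJ$, and $\eta_{ab}\Delta^{m+1}J$. The
linear part must vanish on $h=2\Upsilon\eta$, for which
$P_{ab}=-\p_a\p_b\Upsilon$. This leaves the stated terms.
\end{proof}

\subsection{Vacuum pairs}
Put $s_i=\xi_i\cdot\xi_i$ and $t_i=\xi_i\cdot u_i$. Let
$\Sigma\subset(\C^n)^{2k}$ be the variety defined by
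$u_i\cdot u_i=s_i=t_i=0$ for all $i$.

\begin{prop}\label{OnShell}
If $T$ has degree at least $k$ and vanishes on all vacuum pairs, then the
symbols of $T_k$ vanish on $\Sigma$.
\end{prop}
\begin{proof}
At points of $\Sigma$, the fields \eqref{Waves} solve the linearised vacuum
equations. By polarisation and complexification, it is enough to show that
$T_k(h,a)=0$ for each real-analytic local solution $(h,a)$ of these
equations. Adding $(\Lie_\chi\eta,d\lambda)$ does not change $T_k$, so we
may assume that $h_{bn}=0$ and $a_n=0$ in orthonormal coordinates. It then
suffices to show that $(h,a)$ is tangent to a curve of vacuum pairs near the
origin.

This is the usual Cauchy-Kovalevskaya argument. Consider pairs with
$g=\eta_{nn}(dx^n)^2+\gamma$ and $A_n=0$, where $\gamma$ is a family of
metrics on the level sets of $x^n$. The tangential components of the vacuum
equations form a second-order Cauchy-Kovalevskaya system in $x^n$. The
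remaining equations are the constraints. By the contracted Bianchi identity
and $\delta_A\delta_AF=0$, they hold everywhere once they hold on $x^n=0$.
On that hypersurface, and near the flat pair, the Hamiltonian constraint can
be solved for $\p_1^2\gamma_{22}$. The momentum constraints can be solved
for $\p_1(\p_n\gamma_{22})$ and $\p_1(\p_n\gamma_{1j})$, $1<j<n$, and the
Gauss constraint for $\p_1(\p_nA_1)$. So the constraints form a
Cauchy-Kovalevskaya system in $x^1$ for these unknowns, with the other
initial data free.

Take the free functions, and the data on $x^1=x^n=0$, from
$(\eta+\epsilon h,\epsilon a)$. Solve the two systems in turn, with
$\epsilon$ as an extra variable. This gives an analytic curve of vacuum
pairs through the flat pair. Its tangent is $(h,a)$, by uniqueness for the
linearised systems.
\end{proof}

\section{The ambient connection}\label{AmbientSect}

We recall from \cite[Chapters 2 and 3]{FG} that $g$ has an ambient metric in
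the normal form
\[
\tilde g=2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho,\qquad
g_\rho=g+\textstyle\sum_{j\geq1}g_j\rho^j,
\]
defined near $\rho=0$ in $\R_+\times M\times\R$. For $j<n/2$ the coefficient
$g_j$ is a natural tensor of order $2j$ that vanishes when $g$ is
Ricci-flat, and $g_1=2P$. If $\hat g=e^{2\Upsilon}g$, a change of
coordinates commuting with dilations in $t$ puts the same $\tilde g$ in
normal form for $\hat g$. On $\rho=0$ this change is
$\hat t=e^{-\Upsilon}t$.

Let $A_\rho=A+\sum_{j\geq1}a_j\rho^j$ be a family of connections on $M$. It
defines a connection $\tilde A$ on the ambient space, with curvature
$\tilde F=F_\rho+d\rho\wedge A'_\rho$, where a prime denotes $\p_\rho$.
Define $v$ by $d\mu^{g_\rho}=v\,d\mu^g$, and let $\delta_\rho$ be the
codifferential of $(g_\rho,A_\rho)$. We have $\tilde g^{tt}=0$,
$\tilde g^{t\rho}=t^{-1}$, and $\tilde g^{\rho\rho}=-2\rho t^{-2}$, and the
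ambient volume element is $t^{n+1}v\,dt\,d\mu^g\,d\rho$. So the ambient
Yang-Mills current is $\tilde\delta\tilde F=t^{-2}(\Phi+\varphi\,d\rho)$,
where
\begin{equation}\label{Phi}
\Phi=\delta_\rho F_\rho-2mA'_\rho
+2\rho\,v^{-1}g_\rho\big(vg_\rho^{-1}A'_\rho\big)' .
\end{equation}
The identity $\tilde\delta\tilde\delta\tilde F=0$ reads
$2(m-\rho\p_\rho)(v\varphi)=v\,\delta_\rho\Phi$. Hence $\Phi=O(\rho^m)$ if
and only if $\tilde\delta\tilde F=O(\rho^m)$.

Write $[\rho^j]$ for the coefficient of $\rho^j$. Then $[\rho^j]\Phi$ is
$-2(j+1)(m-j)a_{j+1}$ plus terms involving $a_i$ and $g_i$ only for
$i\leq j$. So the condition $\Phi=O(\rho^m)$, which we impose from now on,
determines $a_1,\dots,a_m$. Each of these $a_j$ is a natural 1-form of order
$2j+1$.

\begin{defn}
For a $G$-invariant symmetric bilinear form $\beta$ on $\fg$, let
\begin{align*}
\fD_nA&=2^m(m!)^2\,[\rho^m]\Phi,\\
L_\beta&=2^m(m!)^2\,[\rho^m]\Big(v\big(\langle F_\rho,F_\rho\rangle
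-2\rho\langle A'_\rho,A'_\rho\rangle\big)\Big),
\end{align*}
where forms are paired using $g_\rho$ and $\beta$. Let
$\cS_\beta=\int_ML_\beta\,d\mu$. If $I$ is a linear combination of complete
contractions of order $n$, each with at least two factors, let $\tilde I$ be
the same expression formed from $(\tilde g,\tilde A)$ and evaluated at
$t=1$, $\rho=0$.
\end{defn}

\begin{prop}\label{Existence}
The 1-form $\fD_nA$ is natural of order $n-1$ and conformally invariant. It
vanishes on vacuum pairs, and its linear part is that of
$(-\Delta)^m\delta_AF$. The action $\cS_\beta$ is conformally invariant, and
its gradient in $A$ is $2\beta(\fD_nA,\cdot\,)$.
\end{prop}
\begin{proof}
Put $\tilde g$ in normal form for $\hat g$, and trivialise the bundle by
parallel transport along the new $\rho$-lines. The condition
$\tilde\delta\tilde F=O(\rho^m)$ is unaffected, so $\tilde A$ is also an
ambient connection for $(\hat g,A)$. The function
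$2\rho t^2=\tilde g(t\p_t,t\p_t)$ is the same in both coordinate systems,
and the pullback of $(\rho t^2)^{-m}\tilde\delta\tilde F$ to $\rho=0$ is
$t^{2-n}[\rho^m]\Phi$. This proves the invariance of $\fD_n$. For a vacuum
pair, $g_\rho=g$ and $A_\rho=A$ give $\Phi=0$. The linearised recursion is
$2(j+1)(m-j)a_{j+1}=\delta da_j$, with $a_0=a$, and this gives the linear
part.

Let $\dot A_\rho$ be the variation of $A_\rho$ induced by a variation
$\dot A$. Integrate by parts on $M$, and use
$[\rho^m](\rho\psi')=m[\rho^m]\psi$ with
$\psi=v\langle\dot A_\rho,A'_\rho\rangle$. The variation of $\cS_\beta$ is
then
\[
2^{m+1}(m!)^2\,[\rho^m]\int_Mv\langle\dot A_\rho,\Phi\rangle\,d\mu
=2\int_M\langle\dot A,\fD_nA\rangle\,d\mu .
\]
(Compare \cite[Theorem 2.1]{Jiang}.) Thus
$\cS_\beta(e^{2\Upsilon}g,A)-\cS_\beta(g,A)$ is independent of $A$. If
$\Upsilon$ is supported in a small ball, we see that this difference is zero
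by taking $A$ flat over the ball. A partition of unity gives the general
case.
\end{proof}

For $n=6$ we have $a_1=\frac12\delta_AF$ and $v=1+\rho J+O(\rho^2)$.
Substitution shows that $\cS_\beta$ is exactly \eqref{GPSaction}. So
$\fD_6$ is the operator $\fD$ of \cite{GPS}.

\begin{prop}\label{AmbientInv}
Suppose that each term of $I$ has at least $k\geq2$ factors. Then $\tilde I$
is a conformally invariant natural scalar of order $n$ and degree at least
$k$. On vacuum pairs, $\tilde I=I$.
\end{prop}
\begin{proof}
First regard all the $g_j$ and $a_j$ as independent tensors, of orders $2j$
and $2j+1$. At $t=1$, $\rho=0$, each component of an ambient covariant
derivative of $\tilde R$ or $\tilde F$ is a universal polynomial in the
covariant derivatives of $R$, $F$, $g_j$, and $a_j$. It has no constant
term, since the ambient pair is flat when all of these vanish. The ambient
contraction is homogeneous of degree $-n$ in $t$, so the substitution
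$(t,\rho)\mapsto(t/c,c^2\rho)$ shows that each monomial of $\tilde I$ has
order $n$. Each monomial has at least $k\geq2$ factors, so each factor has
order at most $n-2$. Therefore only $g_j$ with $j<n/2$ and $a_j$ with
$j\leq m$ occur, and $\tilde I$ is natural. It is conformally invariant
because $(\tilde g,\tilde A)$ also serves for $(\hat g,A)$.

For a vacuum pair take $g_\rho=g$ and $A_\rho=A$, and put $y=t\rho$. Then
$\tilde g=2\,dt\,dy+t^2g$. The vector field $\p_y$ is parallel, and its
contraction into any index of $\tilde\nd^j\tilde R$ or $\tilde\nd^j\tilde F$
is zero. So only components tangent to $M$ contribute to a complete
contraction. For vector fields tangent to $M$, the derivatives $\tilde\nd$
and $\nd$ differ by a multiple of $\p_y$. Hence at $t=1$ these components
are those of $\nd^jR$ and $\nd^jF$.
\end{proof}

\section{Rigidity of conformal invariants}

\subsection{Primary polynomials}
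The operator $K$ lowers the order of vanishing along $\Sigma$ by at most
one. The next proof shows that, below a critical degree, it lowers it by
exactly one.

\begin{prop}\label{SymbolRigidity}
Let $2k\leq n$. Let $f$ be a primary polynomial that is homogeneous of
degree $\ell_i$ in $u_i$, and has degree less than $n+2\ell_i-4$ in $\xi_i$,
for $i=1,\dots,k$. If $f$ vanishes on $\Sigma$, then $f=0$.
\end{prop}
\begin{proof}
We begin with the geometry of $\Sigma$. For one slot, every component of
$\Sigma$ has dimension at least $2n-3$, while the linearly dependent pairs
$(\xi,u)$ in $\Sigma$ form a set of dimension $n$. Since $n\geq5$, the
independent pairs form one orbit of $SO(n,\C)$, and along this orbit the
three defining equations have independent differentials. So $\Sigma$ is an
irreducible reduced complete intersection. The same follows for $k$ slots.
Let
\[
\mathcal B=\C[\xi_i,u_i]/(u_i\cdot u_i),\qquad
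\fa=(s_1,t_1,\dots,s_k,t_k)\subset\mathcal B .
\]
Then $\mathcal B/\fa=\C[\Sigma]$ is a domain and the generators of $\fa$
form a regular sequence. Thus $\bigoplus_\nu\fa^\nu/\fa^{\nu+1}$ is the
polynomial ring over $\C[\Sigma]$ in the $s_i$ and $t_i$.

The $2k$ vectors $\xi_i,u_i$ are linearly independent at a generic point of
$\Sigma$. For one such point, take a basis $y_j,z_j$ of $\C^n$, indexed by
$j$ modulo $n/2$, whose only non-zero inner products are $y_j\cdot z_j=1$,
and put $\xi_i=y_i$ and $u_i=z_{i+1}$.

By \eqref{KDef}, $K$ commutes with multiplication by $u_i\cdot u_i$, so it
acts on $\mathcal B$. Fix a slot and drop its index. Let
$\psi=s^\mu t^\kappa$, and let $c$ be homogeneous of degree $e$ in $\xi$ and
$\ell-\kappa$ in $u$. Write $\psi_s$ and $\psi_t$ for the partial
derivatives of $\psi$. Modulo $\fa^{\mu+\kappa}$,
\begin{align*}
\p_\xi(c\psi)&\equiv c\,(2\xi\psi_s+u\psi_t),\\
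\Delta_\xi(c\psi)&\equiv(2n+4e+4\mu+4\kappa-4)\,c\psi_s
 +2(u\cdot\p_\xi c)\psi_t,\\
(u\cdot\p_\xi)\p_u(c\psi)&\equiv u\,c\psi_t+\xi\,(u\cdot\p_\xi c)\psi_t
 +2\kappa\,\xi\,c\psi_s,\\
\p_\xi\cdot\p_u(c\psi)&\equiv2(\xi\cdot\p_uc)\psi_s
 +(n+e+2\mu+\ell-1)\,c\psi_t .
\end{align*}
In \eqref{KDef} the first of these is multiplied by $e+2\mu+\kappa+1-\ell$.
Adding the four terms gives
\begin{equation}\label{Indicial}
\begin{split}
K_i(c\psi)\equiv{}&\xi\,(2\mu+2\kappa+4-2\ell-n)\,c\psi_s\\
&-u\,\big((n+2\ell-3-\kappa)\,c\psi_t+2(\xi\cdot\p_uc)\psi_s\big).
\end{split}
\end{equation}

Suppose that $f\neq0$ in $\mathcal B$, and let $\nu\geq1$ be maximal with
$f\in\fa^\nu$. Write $f$ as a form of degree $\nu$ in the $s_i,t_i$, with
polynomial coefficients, respecting the degree in each $\xi_i$ and $u_i$.
Consider the equation $Kf=0$ in $\fa^{\nu-1}/\fa^\nu$. By \eqref{Indicial}
it is a linear relation between the vectors $\xi_i,u_i$, so the coefficient
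of each vector vanishes.

Fix a slot $i$ and a monomial in the variables $s_j,t_j$, $j\neq i$, of
degree $\nu-\nu'$ with $\nu'\geq1$. Its coefficient in $f$ has the form
$\sum_\kappa c_\kappa s^{\nu'-\kappa}t^\kappa$, where $\kappa\leq\ell$. The
coefficients of $\xi_i$ and $u_i$ give, on $\Sigma$,
\begin{gather*}
\nu'(2\nu'+4-2\ell-n)\,c_0=0,\\
\kappa(n+2\ell-3-\kappa)\,c_\kappa
=-2(\nu'-\kappa+1)\,\xi\cdot\p_uc_{\kappa-1}\qquad(\kappa\geq1).
\end{gather*}
If $c_0\neq0$, the degree hypothesis gives $2\nu'<n+2\ell-4$. So in all
cases $c_0$ vanishes on $\Sigma$. The vector field $\xi\cdot\p_u$ is tangent
to $\Sigma$, and $n+2\ell-3-\kappa>0$. By induction, every $c_\kappa$
vanishes on $\Sigma$. Each monomial of degree $\nu$ has $\nu'\geq1$ for some
slot, so $f\in\fa^{\nu+1}$. This is a contradiction.

Hence $f$ vanishes whenever all the $u_i$ are null. Since $f$ is harmonic in
each $u_i$, it is zero.
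\end{proof}

\subsection{The rigidity theorem}

\begin{thm}\label{Rigidity}
Let $T$ be a conformally invariant natural tensor of order $w\leq n$, of any
rank and with values in any $\mathbb V$. Suppose that $T$ vanishes on all
vacuum pairs.
\begin{enumerate}
\item[(a)] If the linear part of $T$ is zero, then $T=0$.
\item[(b)] If $T$ depends only on the metric and $w<n$, then $T=0$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $T$ has degree at least $k$, where $2\leq k\leq w/2$. By
Propositions~\ref{InvPrimary} and~\ref{OnShell}, the components of the
symbols of $T_k$ are primary and vanish on $\Sigma$. Each slot has order at
most $n-2$, so the degree in $\xi_i$ is at most $n+\ell_i-4$.
Proposition~\ref{SymbolRigidity} gives $T_k=0$. Now (a) follows from
\eqref{Raise} by induction. In (b), the symbol of $T_1$ has degree $w<n$ in
$\xi_1$. So Proposition~\ref{SymbolRigidity} applies with $k=1$ as well.
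\end{proof}

\begin{remk}
The bounds on the order cannot be improved. For (a), the tensor
$\fD_nA\otimes F$ has order $n+1$ and satisfies the other hypotheses. For
(b), take $\cO_{ab}$.
\end{remk}

\begin{thm}\label{UniqueTensors}
\textup{(a)} A conformally invariant natural $\mathbb V$-valued 1-form of
order $n-1$ vanishes on all vacuum pairs if and only if it equals
$\tau(\fD_nA)$ for a $G$-map $\tau:\fg\to\mathbb V$.

\textup{(b)} A conformally invariant natural 2-tensor of the metric, of
order $n$, vanishes on all Ricci-flat metrics if and only if it is a
constant multiple of $\cO_{ab}$.
\end{thm}
\begin{proof}
The tensors $\fD_nA$ and $\cO_{ab}$ vanish on vacuum pairs. By
Proposition~\ref{LinearParts}, we can remove the linear part of the given
tensor by subtracting $\tau(\fD_nA)$ or a multiple of $\cO_{ab}$. The
difference is zero by Theorem~\ref{Rigidity}.
\end{proof}

Note that the tensors in this theorem are not assumed to be variational or
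divergence-free.

\section{The conformally invariant actions in even dimensions}

In this section we prove the following theorem.

\begin{thm}\label{Classification}
Let $L$ be a natural scalar of order $n$. The following are equivalent.
\begin{enumerate}
\item[(a)] The action $\int_ML\,d\mu$ is conformally invariant.
\item[(b)] $L=\tilde I+c\Pf+\nd_aU^a$, where each term of $I$ has at least
two factors.
\item[(c)] $L=L_\beta+c_1Q+c_2\Pf+\tilde I+\nd_aU^a$, where each term of $I$
has at least three factors.
\end{enumerate}
Here $U^a$ is a natural vector field, $c$, $c_1$, and $c_2$ are constants,
and $\beta$ is a $G$-invariant symmetric form on $\fg$. In \textup{(c)},
$\beta$ and $c_1$ are determined by $L$.
\end{thm}

We argue by induction on the degree. At each stage we replace the leading
term of $L$ by a primary one with the same integral. This takes two steps.

\subsection{Removal of the Schouten tensor}
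Consider the three linearised gauge operators
\begin{equation}\label{GaugeOps}
\lambda\mapsto d\lambda,\qquad \chi\mapsto\Lie_\chi\eta,\qquad
(\chi,\Upsilon)\mapsto\Lie_\chi\eta+2\Upsilon\eta .
\end{equation}
For each of them, let $\cC^0$ be the space of scalar linear
constant-coefficient operators on the field $a$ or $h$, and let $\cC^1$ be
the corresponding space for the gauge parameters. Both are free modules over
$\mathsf S=\R[\xi]$. Composition with the gauge operator maps $\cC^0$ to
$\cC^1$. The cokernel $\cC^2$ is dual to the space of polynomial solutions
of the gauge operator. In the three cases these are the constants, the
Killing fields, and the conformal Killing fields.

Call the three kernels $\mathcal M$, $\mathcal R$, and $\mathcal W$. They
are spanned by the components of the derivatives of the linearisations of
$F$, $R$, and $C$, respectively. For $\mathcal M$ and $\mathcal R$ this
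follows by using radial gauge and normal coordinates. For $\mathcal W$,
recall that the Cotton tensor is a multiple of the divergence of $C$. So
$\mathcal R$ is spanned by the derivatives of $C$ and the totally
symmetrised derivatives of $P$. On $h=2\Upsilon\eta$ the former vanish,
while the latter take arbitrary values at a point.

For $p$ metric slots and $q=k-p$ gauge slots, put
\[
\cK_R=\mathcal R^{\otimes p}\otimes\mathcal M^{\otimes q},\qquad
\cK_C=\mathcal W^{\otimes p}\otimes\mathcal M^{\otimes q}.
\]
In terms of polynomials, $\cK_R$ is defined by the equations
$\xi_i\cdot\p_{u_i}f=0$, and $\cK_C$ by these together with
$\Delta_{u_i}f=0$. The action of $V_b$ preserves the images of the first and
third operators in \eqref{GaugeOps}. So the components of $K$ preserve
$\cK_C$.

\begin{prop}\label{Descent}
Let $2\leq k\leq n/2$, and let $f\in\cK_R$ be $O(\eta)$-invariant of order
$n$.
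\begin{enumerate}
\item[(a)] Suppose that $\int f$ vanishes whenever the field in a metric
slot is pure trace. Then $\int f=\int f'$ for some $O(\eta)$-invariant
$f'\in\cK_C$ of order $n$.
\item[(b)] Suppose that $\int f=0$. Then $f=\zeta\cdot U+f''$, where $U$ is
an equivariant vector with components in $\cK_R$. Here $f''=0$ unless
$p=k=n/2$, in which case $f''$ is a multiple of the symbol of $\Pf$.
\end{enumerate}
\end{prop}
\begin{proof}
Form the tensor product $D^\bullet$, over $\R$, of the complexes
$\cC^0\to\cC^1\to\cC^2$ of the $k$ slots. In the metric slots use the third
operator of \eqref{GaugeOps} for (a), and the second for (b). Let $\cK$ be
$\cK_C$ or $\cK_R$ accordingly. By the K\"unneth formula,
\[
0\to\cK\to D^0\to D^1\to\dots\to D^{2k}\to0
\]
is exact. The last term $E=D^{2k}$ is the tensor product of the
finite-dimensional spaces $\cC^2$.

Let $\mathsf S$ act on this sequence through $\zeta$. A tensor product
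$\mathsf S\otimes H$ is free for this action, for any module $H$. Indeed the
map $\sigma\otimes z\mapsto\sigma\cdot(1\otimes z)$ is unitriangular with
respect to the degree in the first factor. So $D^j$ is free for $j<2k$. Let
a bar denote the quotient by the multiples of the components of $\zeta$.
Dimension shifting gives an exact sequence
\begin{equation}\label{TorSeq}
0\to\Tor_{2k}^{\mathsf S}(E,\R)\to\bar\cK\to\ker(\bar D^0\to\bar D^1)
\to\Tor_{2k-1}^{\mathsf S}(E,\R)\to0 .
\end{equation}
The class of $f$ in $\bar D^0$ is $\int f$, and the kernel in
\eqref{TorSeq} consists of the integrated forms that vanish when any one
field is pure gauge. The groups $\Tor_j$ are the homology of the Koszul
complex $\Lambda^j\R^n\otimes E$. All the maps respect the order and the
action of $O(\eta)$. Each order is finite-dimensional and completely
reducible, so we may pass to invariants of order $n$.

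(a) Here $E$ is a finite-dimensional representation of the conformal
algebra, and $\Tor_j$ is the homology of the subalgebra of translations with
coefficients in $E$. We complexify and apply Kostant's theorem \cite{Ko},
which in this case reads as follows. Take an irreducible
$\mathfrak{so}(n+2)$-module whose highest weight, shifted by the half-sum of
the positive roots, is $(l_0,\dots,l_{n/2})$. Then each
$\mathfrak{so}(n)$-type in the $j$th homology has as its shifted highest
weight this list with $l_{\min(j,n-j)}$ deleted, up to the sign of the last
entry. Now $l_0\geq n/2$, whereas the trivial type has shifted weight
$(n/2-1,\dots,1,0)$. So the trivial type can occur only for $j=0$ or $j=n$.
Since $2k-1$ is odd, $\Tor_{2k-1}$ has no invariants, and (a) follows from
\eqref{TorSeq}.

(b) The class of $f$ in $\bar\cK$ lies in $\Tor_{2k}$, which is a
subquotient of $\Lambda^{2k}\R^n\otimes E$. The first factor has order $2k$.
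In a gauge slot $\cC^2=\R$ has order $0$. In a metric slot $\cC^2$ is
spanned by $\chi_a(0)$, of order $-1$, and $\p_{[a}\chi_{b]}(0)$, of order
$0$. So order $n$ occurs only if $2k=n$, and then only in
$\Lambda^n\R^n\otimes(\Lambda^2\R^n)^{\otimes p}$. This space has no
$O(\eta)$-invariants if $2p<n$, and a one-dimensional space of them if
$2p=n$. In the latter case the symbol of $\Pf$ has zero integral. It is
non-zero in $\bar\cK$, because $\cK$ has no elements of order less than
$2k$. So it spans the invariants in question. Complete reducibility allows
us to choose $U$ equivariant.
\end{proof}

\subsection{Primary representatives}

\begin{prop}\label{DoubleDiv}
Let $k\geq2$, and let $\pi\in\cK_C$ be primary and $O(\eta)$-invariant of
order $n$. If $\pi$ vanishes to second order along $\zeta=0$, then $\pi=0$.
\end{prop}
\begin{proof}
Let $\mathcal N$ be the space of polynomials $\psi(x)$ such that
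$\int\psi\,\pi(\phi)\,dx=0$ for all compactly supported fields. If
$\pi=\sum_{|\alpha|=j}\zeta^\alpha\pi_\alpha$, then $\mathcal N$ contains
the polynomials of degree less than $j$, and
\[
\int x^\alpha\pi(\phi)\,dx=(-1)^j\alpha!\int\pi_\alpha(\phi)\,dx
\qquad(|\alpha|=j).
\]
So $\pi$ vanishes to order $j$ along $\zeta=0$ exactly when $\mathcal N$
contains all polynomials of degree less than $j$. By hypothesis $\mathcal N$
contains the affine functions.

The space $\mathcal N$ is stable under rotations and dilations. It is
therefore a sum of spaces $|x|^{2j}\mathcal H_l$, where $\mathcal H_l$
consists of the harmonic polynomials homogeneous of degree $l$. By
\eqref{Ward} it is also stable under each $V_b$. For $H\in\mathcal H_l$,
\[
V_b\big(|x|^{2j}H\big)=(j+l)\,|x|^{2j}H^+
+\frac{2j+2-n}{2(n+2l-2)}\,|x|^{2j+2}\,b\cdot\p H,
\]
where $H^+$ is the harmonic part of $(b\cdot x)H$. So for $l\geq1$ we can
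pass from $(j,l)$ to $(j,l+1)$, and also to $(j+1,l-1)$ unless $2j+2=n$.
Starting from $(0,1)$, we find that $\mathcal N$ contains
$|x|^{2j}\mathcal H_l$ whenever $2j<n$. Thus $\pi$ vanishes to order $n$
along $\zeta=0$.

The total degree of $\pi$ in the $\xi_i$ is $n-q\leq n$. So $\pi$ is a
polynomial in $\zeta$ and the $u_i$ alone. Since $k\geq2$, each $\xi_i$ can
be varied with $\zeta$ fixed. The equation $\xi_i\cdot\p_{u_i}\pi=0$ then
gives $\p_{u_i}\pi=0$, and so $\pi=0$.
\end{proof}

\begin{prop}\label{PrimaryRep}
Let $2\leq k\leq n/2$, and let $f\in\cK_C$ be $O(\eta)$-invariant of order
$n$. Suppose that $\int f$ is invariant under every $V_b$. Then
$\int f=\int\pi$ for a primary $O(\eta)$-invariant $\pi\in\cK_C$ of order
$n$.
\end{prop}
\begin{proof}
By \eqref{Ward}, the hypothesis says that
\begin{equation}\label{WardZero}
Kf=0\quad\text{on }\zeta=0.
\end{equation}
We construct a primary representative in $\R^N\supset\R^n$ for large $N$,
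keeping the order equal to $n$, and then show that it has no pole at $N=n$.

Let $\cP^0$ be the space of invariant scalar polynomials of order $n$ on
$(\R^N)^{2k}$, and $\cP^1$ the space of equivariant vector-valued
polynomials of order $n-1$. In both the degree in $u_i$ is $\ell_i$. By
Weyl's theorem, elements of $\cP^0$ are polynomials in the inner products of
the $\xi_i$ and $u_i$. Elements of $\cP^1$ are combinations of these $2k$
vectors with such polynomials as coefficients. Since $2k\leq n$, these
expressions are unique for all $N\geq n$. So restriction to $\R^n$
identifies $\cP^0$ and $\cP^1$ with fixed finite-dimensional spaces.

On these spaces the operators $K$, $\zeta\cdot K$, $\Delta_{u_i}$, and
$\xi_i\cdot\p_{u_i}$ depend affinely on $N$. On $\cP^1$ we let
$\zeta\cdot K$ act componentwise. In $K$, the dimension enters only through
$\Delta_{\xi_i}s_i=2N$ and $\p_{\xi_i}\cdot\p_{u_i}t_i=N$. So the
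coefficient of $N$ in $\zeta\cdot K$ is $-\Lambda$, where
\[
\Lambda=\sum_i\big((\zeta\cdot\xi_i)\p_{s_i}+(\zeta\cdot u_i)\p_{t_i}\big).
\]
This is $\sum_i(s_i\p_{s_i}+t_i\p_{t_i})$ plus terms that lower the total
degree in the $s_i,t_i$. Its eigenvalues are therefore non-negative, and
$1+\Lambda$ is invertible. It follows that
\[
\Theta_N=n-N+\zeta\cdot K:\ \cP^1\to\cP^1
\]
is invertible for large $N$, with inverse rational in $N$.

From \eqref{KDef}, the commutator of components $[K_b,\zeta_c]$ is
$\eta_{bc}$ times the order, plus $\sum_y(y_c\p_{y^b}-y_b\p_{y^c})$, where
$y$ runs over the $2k$ vectors. For $U\in\cP^1$ these two terms contribute
$(n-1)U_b$ and $(1-N)U_b$ to $[K_b,\zeta_c]U^c$. Hence
\begin{equation}\label{KDiv}
K_b(\zeta\cdot U)=(n-N)U_b+\zeta_cK_bU^c .
\end{equation}
Since the components of $K$ commute, this gives
\begin{equation}\label{Intertwine}
K(\zeta\cdot Ke)=\Theta_NKe\qquad(e\in\cP^0).
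\end{equation}

Write $f$ as a combination of complete contractions of derivatives of the
linearised $C$ and $F$. The same contractions in dimension $N$ define
$f_N\in\cP^0$. This is rational in $N$, with poles at most at $N=1,2$, and
$f_n=f$. Define rational functions of $N$ by
\[
U_N=\Theta_N^{-1}Kf_N,\qquad \pi_N=f_N-\zeta\cdot U_N .
\]
Let $N$ be a large integer, and take $\cK_C$ in dimension $N$. By
\eqref{Intertwine}, $\Theta_N$ preserves $K(\cP^0\cap\cK_C)$, and hence so
does its inverse. Thus $U_N=Ke$ for some $e\in\cP^0\cap\cK_C$. It follows
that $\pi_N\in\cK_C$, and \eqref{Intertwine} gives $K\pi_N=0$. So the
equations
\begin{equation}\label{AllN}
K\pi_N=0,\qquad \Delta_{u_i}\pi_N=0,\qquad \xi_i\cdot\p_{u_i}\pi_N=0
\end{equation}
hold for all large integers $N$, and therefore identically in $N$.

By \eqref{KDiv} and \eqref{AllN}, we have $Kf_N=(n-N)U_N$ on $\zeta=0$. The
left-hand side is regular at $N=n$, and vanishes there by \eqref{WardZero}.
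So the restriction of $U_N$ to $\zeta=0$ is regular at $N=n$. The 1-jet of
$\pi_N$ along $\zeta=0$ depends only on this restriction and on $f_N$, so it
too is regular.

Suppose that $\pi_N$ has a pole at $N=n$, and let $\pi^*\neq0$ be its
leading Laurent coefficient. By \eqref{AllN}, $\pi^*$ is a primary element
of $\cK_C$ in dimension $n$. By the last paragraph it vanishes to second
order along $\zeta=0$. This contradicts Proposition~\ref{DoubleDiv}. So we
may put $\pi=\pi_n$. It is a primary element of $\cK_C$, and it agrees with
$f$ on $\zeta=0$.
\end{proof}

\subsection{Completion of the classification}

\begin{proof}[Proof of Theorem~\ref{Classification}]
Each of (b) and (c) implies (a), by Propositions~\ref{Existence}
and~\ref{AmbientInv}. For the converses we first establish the following
inductive step.

\smallskip
\emph{Suppose that $L$ satisfies \textup{(a)} and has degree at least $k$,
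where $2\leq k\leq n/2$. Then $L-\tilde I-c\Pf-\nd_aU^a$ has degree at least
$k+1$, for some $c$, some natural $U^a$, and some $I$ with $k$ factors in
each term.}
\smallskip

Let $h$, $a$, and $\Upsilon$ have compact support. Rescaling
$\eta+\epsilon h$ by $e^{2\epsilon\Upsilon}$ shows that $\int L_k(h,a)\,dx$
is unchanged when $2\Upsilon\eta$ is added to $h$. Next, cut off $V_b$ and
$b\cdot x$ outside a neighbourhood of the support of $(h,a)$. The resulting
infinitesimal diffeomorphism and rescaling leave the action unchanged. They
vary $(\eta+\epsilon h,\epsilon a)$ by $\epsilon(V_b\cdot h,V_b\cdot a)$,
plus a term supported where the pair is flat. That term contributes nothing,
because $k\geq2$. So $\int L_k\,dx$ is invariant under $V_b$.

Both invariance properties pass to $\int f$, for each symbol $f$ of $L_k$.
By Propositions~\ref{Descent}(a) and~\ref{PrimaryRep}, $\int f=\int\pi$ with
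$\pi\in\cK_C$ primary and $O(\eta)$-invariant. Write each $\pi$ as a
combination of complete contractions of derivatives of the linearised $R$
and $F$. Restore the invariant forms on $\fg$, and let $I$ be the
corresponding natural scalar. The symbols of $I_k$ are combinations of the
polynomials $\pi$ with their slots permuted, so they are primary. By
Proposition~\ref{Descent}(b), applied to each $f-\pi$, the difference
$L_k-I_k$ is the degree $k$ part of an expression $c\Pf+\nd_aU^a$ of degree
at least $k$.

By Propositions~\ref{AmbientInv} and~\ref{InvPrimary}, the symbols of
$\tilde I_k$ are also primary. Since $\tilde I-I$ vanishes on vacuum pairs,
the symbols of $\tilde I_k-I_k$ vanish on $\Sigma$, by
Proposition~\ref{OnShell}. Each slot has order at most $n-2$, so
Proposition~\ref{SymbolRigidity} gives $\tilde I_k=I_k$. The inductive step
now follows from \eqref{Raise}.

Assume (a). A complete contraction of order $n$ with a single factor is a
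divergence, so we may suppose that $L$ has degree at least~2. The inductive
step preserves (a), and applying it for $k=2,\dots,n/2$ gives (b).

For (c), Proposition~\ref{LinearParts} shows that the linear part of the
gradient in $A$ is given by a $G$-map $\tau:\fg\to\fg^*$. The linearisation
of a gradient is formally self-adjoint, so $\tau=2\beta$ with $\beta$
symmetric. Similarly, when $F=0$ the gradient in $g$ has the same linear
part as that of $c_1\int Q\,d\mu$, for a unique $c_1$. Subtract
$L_\beta+c_1Q$ from $L$, and discard the terms with a single factor. The
remainder $L'$ satisfies (a), and $\int L'_2(h,a)\,dx=0$. Since $2<n/2$,
Proposition~\ref{Descent}(b) shows that $L'$ has degree at least~3 modulo a
divergence. The inductive step for $k\geq3$ gives (c). The last three terms
in (c) do not contribute to the linear parts of the gradients, so $\beta$
and $c_1$ are unique.
\end{proof}

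\section{Applications}

\subsection{Actions with an Einstein sector}

\begin{thm}\label{UniqueActions}
Let $\cS=\int_ML\,d\mu$ be a conformally invariant action.
\begin{enumerate}
\item[(a)] Every vacuum pair solves the Euler-Lagrange equations of $\cS$
for variations of the connection if and only if, for some $\beta$, the
difference $\cS-\cS_\beta$ is independent of the connection on each bundle.
\item[(b)] Suppose that $L$ depends only on the metric. Then every
Ricci-flat metric solves the Euler-Lagrange equations of $\cS$ if and only
if
\[
L=c_1Q+c_2\Pf+\nd_aU^a
\]
for constants $c_1,c_2$ and a natural vector field $U^a$.
\end{enumerate}
\end{thm}
\begin{proof}
The stated forms are sufficient, since $\fD_nA$ and $\cO_{ab}$ vanish on
vacuum pairs. For the converse in (a), Theorem~\ref{UniqueTensors} shows
that the gradient is $\tau(\fD_nA)$. As above, $\tau=2\beta$ with $\beta$
symmetric. So $\cS-\cS_\beta$ has zero gradient in $A$.

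In (b), Theorem~\ref{UniqueTensors} shows that the integral of $L'=L-c_1Q$
has zero gradient, for some $c_1$. Modulo a divergence, $L'$ has degree at
least~2. If it has degree at least $k$, then $\int L'_k\,dx=0$. By
Proposition~\ref{Descent}(b) and \eqref{Raise}, subtracting a divergence and
a multiple of $\Pf$ raises the degree. This does not change the gradient, so
we conclude by induction.
\end{proof}

Part (b) proves the conjecture of \cite{BR}, under the weaker hypothesis
that the Ricci-flat metrics, rather than all Einstein metrics, are
solutions. If $\fg$ is compact and simple, then $\beta$ is unique up to
scale. In that case (a) characterises the energy of \cite{GLWZ} by the
property established for it in \cite{BGKW}.

\subsection{The tractor connection and the obstruction tensor}
We use the tractor notation of \cite[Section 6.1]{GPS}; see also \cite{BEG}.
Let $G$ be the full orthogonal group of the tractor metric. A metric $g$
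determines splitting operators $Y^D$, $Z^{Dc}$, and $X^D$, with
\begin{equation}\label{Splitting}
\begin{gathered}
\nd_aX^D=Z^D{}_a,\qquad \nd_aY^D=P_{ac}Z^{Dc},\\
\nd_aZ^D{}_c=-P_{ac}X^D-g_{ac}Y^D.
\end{gathered}
\end{equation}
Put $W^D{}_E{}^e=X_EZ^{De}-X^DZ_E{}^e$. If $A_{abc}$ is the Cotton tensor,
the tractor curvature $\Omega$ satisfies
\begin{equation}\label{TractorCurv}
\begin{aligned}
\Omega_{ab}{}^D{}_E&=Z^{Dd}Z_E{}^eC_{abde}+W^D{}_E{}^eA_{eab},\\
\nd^a\Omega_{ac}{}^D{}_E&=(n-4)Z^{Dd}Z_E{}^eA_{cde}+W^D{}_E{}^eB_{ec}.
\end{aligned}
\end{equation}

Let $\cE$ be any conformally invariant natural $\fg$-valued 1-form of order
$n-1$. The complexification of $\fg$ is simple. So by
Proposition~\ref{LinearParts}, the linear part of $\cE$ is that of
$\kappa(-\Delta)^m\delta_AF$ for a constant $\kappa$.

\begin{thm}\label{Tractor}
If $\cE(\nd^{\cT})=0$ for all Ricci-flat metrics, then on every conformal
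$n$-manifold
\[
\cE(\nd^{\cT})_c{}^D{}_E
=(-1)^{n/2-1}\kappa\,(X_EZ^{De}-X^DZ_E{}^e)\,\cO_{ce}.
\]
In particular this holds for $\cE=\fD_n$, with $\kappa=1$.
\end{thm}
\begin{proof}
By \eqref{Splitting} and \eqref{TractorCurv}, the coefficients of
$\cE(\nd^{\cT})$ in the splitting are natural tensors of $g$. The
coefficient of $Y\wedge Z$ has order $n-2$, those of $Z\wedge Z$ and
$X\wedge Y$ have order $n-1$, and that of $X\wedge Z$ has order $n$. They
all vanish for Ricci-flat metrics. A conformal change acts triangularly on
the splitting, so each coefficient is conformally invariant once those of
lower order vanish. Two applications of Theorem~\ref{Rigidity}(b) show that
only the last coefficient can be non-zero. By
Theorem~\ref{UniqueTensors}(b), it is a multiple of $\cO_{ce}$.

To find the multiple we work modulo terms of degree at least~2. Then
$\cE(\nd^{\cT})_c=(-1)^{m+1}\kappa\Delta^m\nd^a\Omega_{ac}$. Apart from
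terms containing $P$, the rules \eqref{Splitting} never produce $X\wedge Z$.
So the coefficient of $W^D{}_E{}^e$ is $(-1)^{m+1}\kappa\Delta^mB_{ec}$, as
required.

Finally, \eqref{TractorCurv} shows that $(g,\nd^{\cT})$ is a vacuum pair
when $g$ is Ricci-flat. So $\fD_n$ satisfies the hypothesis.
\end{proof}

For $\cE=\fD_6$ this is Theorem~6.1 of \cite{GPS}, including the factor
$16$. For $\cE=\fD_n$ it is the extension proved in \cite{BGKW}.

\subsection{The actions in dimension 6}

\begin{thm}\label{Six}
Let $n=6$. Up to invariant actions of the metric alone, the conformally
invariant actions are exactly
\[
\int_M\Big(\langle F,Q_2^AF\rangle_\beta
+\theta(F_a{}^b,F_b{}^c,F_c{}^a)
+C^{abcd}\beta'(F_{ab},F_{cd})\Big)\,d\mu ,
\]
where $\beta$ and $\beta'$ are $G$-invariant symmetric forms and $\theta$ is
a $G$-invariant alternating 3-form on $\fg$. If $G$ is the orthogonal group
of the tractor metric, then the gradient in $A$ vanishes at the tractor
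connection of every obstruction-flat metric if and only if $\theta=0$ and
$\beta'=0$.
\end{thm}
\begin{proof}
In Theorem~\ref{Classification}(c), $I$ is now cubic in the undifferentiated
curvatures. Replacing $R$ by $C$ in $I$ gives a conformal invariant that
agrees with $\tilde I$ on vacuum pairs. By Theorem~\ref{Rigidity} it equals
$\tilde I$. A 2-tensor obtained by contracting $C\otimes C$ is a multiple of
the symmetric tensor $C_{acde}C_b{}^{cde}$, so there is no term linear in
$F$. The other terms containing $F$ are those displayed.

For the tractor group, $\theta$ and $\beta'$ are unique up to scale. The
gradients of the two cubic terms are then multiples of
$\nd^a[F_{ae},F^e{}_b]$ and $\nd^a(C_{abef}F^{ef})$. In view of
Theorem~\ref{Tractor}, it suffices to show that no non-trivial combination
of these vanishes at the tractor connection of every Ricci-flat metric. For
such metrics, their $Z\wedge Z$ coefficients are obtained by substituting
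$C_{ab}{}^c{}_d$ for $F_{ab}$. By Proposition~\ref{OnShell}, it is enough to
show that the resulting symbols are linearly independent at one point of
$\Sigma$.

Let $\omega_i$ be the skew endomorphism
$y\mapsto(u_i\cdot y)\xi_i-(\xi_i\cdot y)u_i$. On $\Sigma$, the linearised
Weyl tensor of \eqref{Waves} is a non-zero multiple of
$\omega_i\otimes\omega_i$. So the two symbols are non-zero multiples of
\[
[\omega_1,\omega_2]\zeta\otimes[\omega_1,\omega_2]
\quad\text{and}\quad
\Tr(\omega_1\omega_2)\,
(\omega_1\zeta\otimes\omega_2+\omega_2\zeta\otimes\omega_1).
\]
Choose $\xi_1\cdot\xi_2=u_1\cdot u_2=1$, with all other inner products zero.
Then $\Tr(\omega_1\omega_2)=-2$. The endomorphisms $\omega_1$, $\omega_2$,
and $[\omega_1,\omega_2]$ send $\zeta$ to the independent vectors $-u_1$,
$-u_2$, and $\xi_2-\xi_1$. So these endomorphisms are independent, and hence
so are the two symbols.
\end{proof}

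\begin{remk}
For $n\geq8$, the behaviour at the tractor connection no longer determines
the action. Let $C^j$ be the $j$th power of the Weyl tensor acting on
2-forms, and put
\[
\sigma_j=(C^j)^{abcd}\big(\Tr(F_{ab}F_{cd})+C_{ab}{}^{ef}C_{cdef}\big).
\]
By \eqref{TractorCurv}, these conformal invariants vanish when
$A=\nd^{\cT}$. So the invariant action $\int\sigma_0\sigma_{n/2-4}\,d\mu$
has zero gradient at every tractor connection. Its part quartic in $F$ is
non-zero and contains no derivatives of curvature, so
Proposition~\ref{Descent}(b) shows that the action does depend on the
connection. The characterisation in Theorem~\ref{UniqueActions}(a), by
contrast, holds in every even dimension $n\geq6$.
\end{remk}

\end{document}
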